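\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}\newcommand{\bR}{\mathbf R}
\newcommand{\g}{\mathfrak g}\newcommand{\mf}{\mathfrak}\newcommand{\mc}{\mathcal}
\newcommand{\SU}{\mathrm{SU}}\newcommand{\U}{\mathrm U}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\tr}{\operatorname{tr}}\newcommand{\bs}{\backslash}

\begin{document}
\title{Quantum variance on complex hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
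We prove asymptotic formulas for the harmonically weighted quantum variance of Hecke eigenforms on the compact ball quotients attached to cubic division algebras. For holomorphic forms of varying vector weight, the limit is a multiple of the classical variance on each Hecke eigenspace. We also treat Maass forms of varying weight. The main tool is the minimal representation of $E_6$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The quantum variance problem asks for the mean square of the deviation of the mass $|\varphi|^2$ of an eigenfunction from the uniform measure. For cusp forms it has been solved, as far as we know, only on forms of $\GL_2$. This paper solves it for two families of automorphic forms on $\SU(2,1)$.

\subsection{Background}
Feingold and Peres \cite{FP} predicted that the quantum variance is governed by the variance of the classical system. On a general negatively curved manifold, the known bound saves only a logarithm over the trivial one \cite{Ze}. Luo and Sarnak \cite{LS} found the asymptotic for holomorphic Hecke eigenforms on the modular surface, averaged over the weight. Zhao \cite{Zh} and Sarnak--Zhao \cite{SZ} treated Maass forms, and Nelson \cite{N} treated compact quaternionic surfaces. In each case the limit is the classical variance, multiplied on each Hecke eigenspace by an arithmetic constant. In higher rank there are results for degenerate Eisenstein series \cite{CDK}.

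On a compact complex hyperbolic surface there is no Fourier expansion. No formula of Watson's type is available either, because invariant trilinear forms are not unique.

\subsection{The surfaces}
Let $E$ be an imaginary quadratic field. Let $D$ be a central division algebra of degree $3$ over $E$, with an involution $*$ of the second kind and of signature $(2,1)$. Put
\[ \bG=\SU(D),\qquad G=\bG(\R)=\SU(2,1),\qquad \Gamma=\bG(\Q)\cap K_f, \]
where $K_f=\prod K_p$ is open and each $K_p$ is a special maximal compact subgroup. Let $\T\subset K\subset G$ be the diagonal torus and the standard maximal compact subgroup. Then $Y=\Gamma\bs G/K$ is a compact ball quotient, and $\mc P=\Gamma\bs G/\T$ is its projectivised tangent bundle. A subscript $0$ on a function space means ``of mean zero''.

The Hecke operators of $\U(D)$ give a decomposition into irreducible representations of $G$,
\begin{equation}\label{dec} L^2_0(\Gamma\bs G)=\bigoplus\nolimits_{\pi\in\mc A}\pi . \end{equation}
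Here $\mc A$ is the set of infinite-dimensional automorphic representations of $\U(D)$ with a $K_f$-fixed vector, up to twist by characters. Fix any sufficiently large finite set $S\ni\infty$ of places. As in \cite{LS,N}, we use the harmonic weights
\[ \iota_\pi=L^S(1,\pi,\Ad)>0, \]
where the adjoint $L$-function has degree $8$.

\subsection{Main result}
Let $\mc A_{k,l}$ consist of the $\pi$ isomorphic to the holomorphic discrete series of weight $\det^k\otimes\,\mathrm{Sym}^l$. Let $\varphi_\pi$ be a unit extreme weight vector of $\pi$. These vectors form the Hecke eigenbasis of the Picard modular forms of that weight, which are the holomorphic sections of a line bundle on $\mc P$. Put $\mu_\pi(\Psi)=\int\Psi|\varphi_\pi|^2$.

\begin{thm}\label{main}
There is a positive semidefinite Hermitian form $Q$ on $C_0^\infty(\mc P)$ such that, for every compact Jordan measurable $\mc R\subset(0,\infty)^2$,
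\[ \lim_{T\to\infty}\frac1{T^2}\sum_{(k,l)\in T\mc R}\ \sum_{\pi\in\mc A_{k,l}}
\iota_\pi\,\mu_\pi(\Psi_1)\overline{\mu_\pi(\Psi_2)}=\operatorname{area}(\mc R)\,Q(\Psi_1,\Psi_2). \]
It has the following properties.
\begin{itemize}
\item[(i)] If $\Psi_1,\Psi_2\in\sigma\in\mc A$, then $Q(\Psi_1,\Psi_2)=c(\sigma)\langle\Psi_1,\Psi_2\rangle$ for a constant $c(\sigma)\ge0$.
\item[(ii)] If $\Psi_i\in\sigma_i$ and $\sigma_2\notin\{\sigma_1,\sigma_1^\vee\}$, then $Q(\Psi_1,\Psi_2)=0$.
\item[(iii)] One has $c(\sigma)>0$ for infinitely many $\sigma$ with a $K$-fixed vector.
\end{itemize}
\end{thm}

Each $\mc A_{k,l}$ in the sum has $\asymp T^3$ elements. So the weighted mean square of $\mu_\pi(\Psi)$ is $O(T^{-3})$, as for a random orthonormal basis. By (iii), this is sharp already for functions on $Y$. The $L^2$ inner product in (i) is the classical variance in the holomorphic setting.

\subsection{Maass forms}
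Suppose that $\pi$ is a unitary principal series, with parameter $\lambda_\pi=(m_\pi,t_\pi)\in\Z\times(0,\infty)$. Its $\SU(2)$-fixed unit vector $\varphi_\pi$ is a Hecke--Maass form of weight $m_\pi$ on $Y$. Define $\mu_\pi$ on $C^\infty(Y)$ as before.

\begin{thm}\label{maass}
For $\Psi_1,\Psi_2\in C_0^\infty(Y)$ and $h\in C_c(\R\times(0,\infty))$, the quantity
\[ \frac1{T^2}\sum_\pi h(\lambda_\pi/T)\,\iota_\pi\,\mu_\pi(\Psi_1)\overline{\mu_\pi(\Psi_2)} \]
has a finite limit as $T\to\infty$. In particular, the $\asymp T^4$ Hecke--Laplace eigenfunctions on $Y$ with $t_\pi\le T$ satisfy $\sum\iota_\pi|\mu_\pi(\Psi)|^2\ll_\Psi T^2$.
\end{thm}

The proof also covers microlocal lifts.

Both asymptotics average over two parameters. We do not obtain asymptotics for the thinner families $l=0$ and $m_\pi=0$, and for the latter the expected order is $T$ rather than $T^2$. We do not remove the weights $\iota_\pi$, nor do we evaluate $c(\sigma)$ as an $L$-value.

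\subsection{Method of proof}
Nelson \cite{N} writes the variance on a quaternion algebra as the norm of a theta function, and then applies equidistribution of translates. We carry out that plan with the minimal representation of $E_6$ in place of the Weil representation, using the see-saw
\[ \bG'\subset G_2,\qquad \bG\subset\bG\times\bG, \]
where $\bG'$ is the quasi-split form of $\bG$. This see-saw was studied for split $p$-adic groups by Baki\'c, Gan and Savin \cite{BGS}.

We lift $\Psi$ to a cusp form on $G_2$ and restrict it to $\bG'$. By the Lapid--Mao formula, proved for unitary groups by Morimoto \cite{Mo}, the Whittaker integral of the matrix coefficient of this restriction is a variance sum. To pass that integral through the spectral decomposition at the finite places, we use the uniform stabilisation of \cite[Proposition 2.3]{LM} in the manner of Gan and Wang \cite[Section 3]{GW}. At the real place we prove a substitute which is uniform in $T$.

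Increasing $T$ amounts to translating the cusp form on $G_2$, so equidistribution gives the limit. A further symmetry coming from $G_2$ then determines its shape.

\section{Preliminaries}

Write $[\mathbf L]=\mathbf L(\Q)\bs\mathbf L(\A)$, with its probability measure. Groups act on functions by right translation. The letter $c$ denotes non-zero constants depending only on the fixed data, and $\langle\,,\rangle$ on $\g=\mf{su}(2,1)$ is the trace form.

\subsection{The case under consideration}\label{case}
By \cite[Chapter 14]{Ro}, $\U(D)$ has multiplicity one. Moreover, each $\pi\in\mc A$ has a cuspidal base change $\pi_E$ to $\GL_3$, given at split primes by the local Jacquet--Langlands correspondence.

At a prime where $D$ ramifies, $\pi_p$ is a character, so $\pi_E$ is a twisted Steinberg representation there. Hence $\pi_E$ is not automorphically induced, and $\pi$ has no non-trivial self-twist. Fourier expansion along $[\U(1)]$ now shows that restriction to $[\bG]$ is isometric on $\pi$, and that distinct twist classes have orthogonal restrictions. The Iwasawa decomposition gives $\dim\pi_p^{K_p}=1$. With strong approximation, this proves \eqref{dec}.

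\subsection{Notation}
Let $J=\{X\in D:X^*=X\}$, with norm $n(X)$ and adjoint $X^\sharp$. Let $\bH$ be the adjoint group of type $E_6$ attached to $J$ and the split octonions. It contains the split group $G_2$, which commutes with $\mathrm{PU}(D)$. In turn, $G_2$ contains $\bG'=\SU(V)$ for an isotropic Hermitian $3$-space $V$ over $E$.

Galois twisting of the decomposition
\[ \mf e_6=\mf{sl}_3^{\oplus3}\oplus(3\otimes3\otimes3)\oplus(3\otimes3\otimes3)^* \]
gives a map $\bG'\times\bG\times\bG\to\bH$, under which the diagonal $\bG$ commutes with $G_2$. It extends to the subgroup $\bR\subset\U(V)\times\U(D)\times\U(D)$ whose split form is $\{(g_1,g_2,g_3)\in\GL_3^3:\prod\det g_i=1\}$.

The relative root system of $\bH$ is of type $G_2$, with simple roots $\alpha$ (short) and $\beta$ (long). The root group $U_\gamma=\{x_\gamma(\cdot)\}$ is a line for long $\gamma$, and a copy of $J$ for short $\gamma$. Let $e_\gamma$ be the root vectors of $G_2$.

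Let $\bM\bN$ be the Heisenberg parabolic. The centre of $\bN$ is $Z=U_{3\alpha+2\beta}$, on which $\bM$ acts by a character $\nu$. The simply connected cover $\bM^1$ of $\bM^{\rm der}$ is the special unitary group of a hyperbolic plane over $D$. The group $\bN'=\bG'\cap\bN$ is maximal unipotent in $\bG'$ and contains $Z$.

The characters of $[\bN]$ form a right $\bM$-module $W$ of dimension $20$. Let $\Omega\subset W$ be the orbit of highest weight vectors. We need two descriptions of it.

First, $W=\Q\oplus J\oplus J\oplus\Q$, dual to the roots $3\alpha+\beta$, $2\alpha+\beta$, $\alpha+\beta$, $\beta$. Since $D$ is a division algebra, $\Omega(\Q)$ consists of the vectors
\begin{equation}\label{chart} [a,X]=a(1,X,X^\sharp,n(X))\quad(a\ne0),\qquad (0,0,0,d)\quad(d\neq0). \end{equation}
The element $x_\alpha(X')$ sends $[a,X]$ to $[a,X+X']$. An element $t$ of the split torus sends it to $[(3\alpha+\beta)(t)a,\alpha(t)^{-1}X]$. The stabiliser of $\omega_1=[1,0]$ in $\bM^1$ is $\mathrm{Res}_{E/\Q}\mathrm{SL}_1(D)\ltimes J$.

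Second, $W=E\oplus D$ under $\bG\times\bG$, and the first coordinate is restriction to $\bN'$. On $\Omega$, a pair $(b,X)$ satisfies $XX^*=b\bar b$ and $X^\sharp=bX^*$. Thus $b\ne0$ on $\Omega(\Q)$, and the points with $b=1$ are
\[ \omega_g=(1,g)\quad(g\in\bG),\qquad\text{with}\quad \omega_g\cdot(x,y)=\omega_{x^{-1}gy}. \]
Let $\psi$ be the character of $\bN$ given by $\omega_1$. Its restriction to $\bN'$ is generic.

To compare the two descriptions, write $W_\C=\wedge^3(\C^3\otimes\C^2)$. The two copies of $G$ act on $\C^3\otimes f_\mp$, and the split torus has eigenvectors $f_-\pm f_+$ in $\C^2$. Identify $J_\R$ with $\mf u(2,1)$ by an imaginary scalar. For the standard basis $\epsilon_i$ of $\C^3$, we have
\[ \omega_g=\bigwedge_i(\epsilon_i f_++g\epsilon_i f_-),\qquad
[a,X]=a\bigwedge_i\big(\epsilon_i(f_-+f_+)+X\epsilon_i(f_--f_+)\big). \]
Replacing $\epsilon_i$ by $g^{-1/2}\epsilon_i$ gives, for small $X\in\g$,
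\begin{equation}\label{cayley} \omega_{\exp X}=[\det\cosh(X/2),\ \tanh(X/2)]. \end{equation}
Likewise, $\bN'/Z$ is spanned over $\C$ by $f_\pm^3$. Expanding these cubes in the eigenvectors shows that $\operatorname{Lie}\bN'(\R)$ has a basis
\begin{equation}\label{basis} u_1\in\R^\times e_{3\alpha+\beta}+\R e_{\alpha+\beta},\quad
u_2\in\R^\times e_{2\alpha+\beta}+\R e_\beta,\quad z=[u_1,u_2]. \end{equation}
We scale $u_1$ so that $d\psi(u_1)=i$.

\subsection{The minimal representation}
At a prime $p$ where $\bH$ splits, the minimal representation $\Pi_p$ is generated by the spherical vector in the unnormalised induction of $|\nu|^2$. By \cite[Theorem 6.1]{MS}, there is an exact sequence
\begin{equation}\label{MSeq} 0\to C_c^\infty(\Omega(\Q_p))\to(\Pi_p)_Z\to(\Pi_p)_{\bN}\to0 . \end{equation}
On the first term, $\bN$ acts through the characters $\omega$, and $m\in\bM$ acts by $|\nu(m)|^2$ times translation. The following construction is standard (compare \cite{GRS}). We include it for our form of $E_6$.

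\begin{lem}
There is a non-zero automorphic representation $\Pi$ of $\bH$ which is $\Pi_p$-isotypic at almost all primes split in $E$.
\end{lem}

\begin{proof}
Let $\chi_E$ be the quadratic character of $E$. Let $S_0$ consist of $\infty$ and the primes where $E$ or $D$ ramifies. Form the Eisenstein series induced, without normalisation, from $\chi_E(\nu)|\nu|^s$, with sections spherical outside $S_0$. Its constant term along the minimal parabolic is a sum of intertwining operators $M_0,\dots,M_5$.

Write $\zeta$ and $L=L(\cdot,\chi_E)$ for the Euler products outside $S_0$, and put $\Lambda(s)=L(s)\zeta(s-1)L(s-2)$. The Gindikin--Karpelevich factor of $M_j$ is the product of the first $j$ of
\[ \frac{L(s-1)}{L(s)},\quad\frac{\Lambda(s-4)}{\Lambda(s-1)},\quad\frac{\zeta(2s-11)}{\zeta(2s-10)},\quad
\frac{\Lambda(s-7)}{\Lambda(s-4)},\quad\frac{L(s-10)}{L(s-9)}. \]
Since $S_0$ contains a split prime, $L(0)=0$. Also $L$ has a simple zero at $-1$. So all five products are holomorphic at $s=9$, and the last is non-zero.

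At $v\in S_0$, factor the local operators into operators of rank one. At $s=9$ their exponents are positive, with two exceptions. One occurs for non-split $v$ and has character $\chi_{E,v}\ne1$, so it is holomorphic. The other is the last factor of $M_5$, with character $\chi_{E,v}|\cdot|^{-1}$. It is holomorphic for finite $v$. At $\infty$ it acts on each odd weight $r$ by a non-zero multiple of
\[ \Gamma(s-10)\big/\,\Gamma\big(\tfrac{s-9+r}2\big)\Gamma\big(\tfrac{s-9-r}2\big), \]
so it has a simple pole with injective residue.

No local intertwining operator vanishes identically. Hence $M_5$ alone has a pole at $s=9$. The constant term embeds the residual representation in the induction of $\chi_E(\nu)|\nu|^2$, which proves the lemma.
\end{proof}

We take $\Pi$ to be smooth, so that at each finite level it is a Fr\'echet representation of moderate growth. For $\Theta\in\Pi$, subscripts denote constant terms and Fourier coefficients. Put $U=U_{3\alpha+\beta}Z$.

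\begin{lem}\label{four}
\begin{itemize}
\item[(a)] $\Theta_Z=\Theta_{\bN}+\sum_{\omega\in\Omega(\Q)}\Theta_\omega$.
\item[(b)] $\Theta_\omega$ is left invariant under the stabiliser of $\omega$ in $\bM^1(\A)$. It transforms by $|\nu|^2$ under the stabiliser in $\bM(\R)^\circ$.
\item[(c)] $\Theta_{\bN}$ is left $\bM^1(\A)$-invariant, and $\Theta_U$ is left invariant under the diagonal $\bG(\A)$.
\item[(d)] $\Theta_{\omega_1}(1)\ne0$ for some $\Theta$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows from \eqref{MSeq} at one prime. By \eqref{MSeq}, the stabiliser of $\omega$ acts on $\Theta_\omega$ by $|\nu|^2$ at almost all split primes, and its rational points act trivially. Strong approximation gives the first claim of (b). For the second, take $\omega=\omega_1$. It remains to consider the torus $\ker(3\alpha+\beta)\cong\GL_1$. The closure of the group generated by $\Q^\times$ and almost all split $\Q_p^\times$ is $\ker\chi_E$, which contains $\R_{>0}$. This proves (b).

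By \eqref{chart}, $\Theta_U=\Theta_{\bN}+\sum_d\Theta_{(0,0,0,d)}$, which is left $U_{\alpha+\beta}(\A)$-invariant. The reflection in $\beta$ normalises $U$, so $\Theta_U$ is also $U_\alpha(\A)$-invariant. Hence so is $\Theta_{\bN}$. The rational conjugates of $U_\alpha(\A)$ generate a dense subgroup of $\bM^1(\A)$. With (b), this gives (c).

If (d) failed, then $\Theta_Z=\Theta_{\bN}$ for all $\Theta$. Every non-trivial character of $[U]$ is rationally conjugate to one trivial on $Z$, so $\Theta=\Theta_U$. Then $U(\Q_p)$ would act trivially on $\Pi$, which is false.
\end{proof}

For $\Psi\in C_0^\infty(\Gamma\bs G)$, define the theta lift
\[ \theta(\Theta,\Psi)(g)=\int_{[\bG]}\Theta((x,x)g)\Psi(x)\,dx,\qquad g\in G_2(\A). \]
The group $U$ lies in the unipotent radicals of both maximal parabolics of $G_2$. By (c), the lift is therefore cuspidal. So it and its derivatives are bounded, by continuous seminorms of $\Theta$ \cite[I.2]{MW}.

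\subsection{Profiles}
Take $S$ so large that all our data, including a $\Theta$ as in (d), are unramified outside $S$. Put $S_f=S\setminus\{\infty\}$. For $\Theta$ spherical outside $S$, part (b) defines a function on an open subset of $\Omega(\Q_S)$ by
\[ \mf f_\Theta(\omega_1m)=|\nu(m)|^{-2}\Theta_{\omega_1}(m),\qquad m\in\bM(\R)^\circ\times\bM^1(\Q_{S_f}). \]
At $p\notin S$, Fourier coefficients vanish on non-integral characters and are unchanged by $\bM^1(\Z_p)$.

Convolution of $\Theta$ with a function on $\bN(\Q_v)$ multiplies $\mf f_\Theta$ by its Fourier transform. Starting from (d), we cut down in this way to a small neighbourhood of $\omega_1$ at $S_f$, and then average over $K_f\times K_f$. Let $\mc K\subset\bH(\A_f)$ be a level of the resulting vector which contains the image of $K_f\times K_f$.

Let $e$ be the average of $\psi(n)^{-1}n$ over a compact open subgroup of $\bN'(\Q_{S_f})$. By \cite[Proposition 2.3]{LM}, we can choose this subgroup so that it computes the stable Whittaker integrals of all matrix coefficients of $\bG'(\Q_{S_f})$ of level $\mc K$. After applying $e$, our vector has $\mf f_\Theta=\phi\otimes\phi_f$, where
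\[ \phi(\omega_1)\ne0,\qquad \phi_f(\omega_g)=\prod\nolimits_{p\in S_f}1_{K_p}(g_p). \]

Fix this $\phi_f$. We say that $\Theta\in e\Pi^{\mc K}$ has \emph{profile} $\phi$ if $\mf f_\Theta=\phi\otimes\phi_f$, where $\phi(a,X)$ is a Schwartz function in the chart \eqref{chart} whose support in $a$ is compact in $(0,\infty)$.

\begin{lem}\label{profile}
Let $\kappa(a,s,X)$ be a Schwartz function supported over a fixed compact set of $(a,s)\in(0,\infty)\times\R$. There is a $\Theta^\kappa$, depending linearly and continuously on $\kappa$, such that $x_{-\beta}(s)\Theta^\kappa$ has profile $\kappa(\cdot,s,\cdot)$ for all $s$.
\end{lem}

\begin{proof}
Attach to $\Theta$ the function $\mf f_{x_{-\beta}(s)\Theta}([a,X])$ of $(a,s,X)$. The group $(U_{2\alpha+\beta}U)(\R)$ is abelian and is normalised by $U_{-\beta}$. It acts on this function through the character with coordinates $(aX,a,\pm as)$. So convolution multiplies the function by any element of $C_c^\infty(\{a>0\})$.

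The groups $U_\alpha$ and $U_{-\beta}$ commute, and they translate $X$ and $s$. The centre of $\bM$ rescales $a$ and $s$. Starting from the vector above, a partition of unity gives a vector whose function is $1$ on any prescribed compact set.

Finally, write $\kappa$ as a sum of lattice translates, in $X$, of functions supported in one such set. The pieces decrease rapidly, while translation by $U_\alpha(\R)$ has polynomial growth. So the corresponding sum of vectors converges.
\end{proof}

\section{Spectral decomposition}

In this section we express variance sums as Whittaker integrals of matrix coefficients. For $\pi\in\mc A$, let $[\Psi]$ be multiplication by $\Psi$ followed by projection to $\pi$. For a test function $f$ on $G$, put
\[ \tr_\pi(f,\Psi)=\tr([\Psi]\pi(f)). \]
For $b\in C_c^\infty(G)$, write $b*\Psi=\int b(g)\,g\Psi\,dg$. Then
\begin{equation}\label{conj} \tr_\pi(f,b*\Psi)=\tr_\pi(f^b,\Psi),\qquad f^b(x)=\int_G b(g)f(gxg^{-1})\,dg. \end{equation}

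\subsection{The Lapid--Mao formula}
Fix $m=100$. For smooth vectors $F,F'$ in $L^2([\bG'])$, set
\[ I(F,F')=\int_{\bN'(\R)}\langle n\,u_1^mF,\,u_1^mF'\rangle\,\psi(n)^{-1}\,dn . \]
We show in Proposition \ref{decay} that this converges absolutely and is bounded by Sobolev norms. So it can be computed term by term in a spectral decomposition. Let $\mc W(F)$ be the $\psi$-Whittaker coefficient of $F$ at the identity.

\begin{lem}\label{LMlem}
Let $F,F'$ have level $\mc K$ and be restrictions of vectors in a cuspidal representation $\tau$ of $\U(V)$. If $\tau$ is not globally generic, then $I(eF,eF')=0$. If $\tau$ is generic and has the same base change as some $\pi\in\mc A$, then
\[ I(eF,eF')=c\,\iota_\pi\,\mc W(F)\overline{\mc W(F')},\qquad c>0 . \]
\end{lem}

\begin{proof}
By the choice of $e$, the left side is a fixed multiple of the product of the local Whittaker integrals at $S$.

At $\infty$, our integral agrees with the one in \cite[Section 2.5]{LM}. This is clear for discrete series. In a principal series, $n\mapsto(u_1^mv)(wn)$ is integrable on $\bN'(\R)$, since each derivative lowers the order of growth by one. Fubini's theorem then gives the product of Jacquet integrals which is used there as the definition. For non-generic $\tau_\infty$ the integral vanishes, because it defines a continuous Whittaker functional.

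If $\tau$ is not globally generic, then some $\tau_v$ with $v\in S$ is not generic, by \cite{Ro,GeRS}. This gives the first claim.

For generic $\tau$ with cuspidal base change, \cite[Theorem 1.2]{Mo} says that the product of the local integrals at $S$ is a fixed multiple of $L^S(1,\tau,\Ad)\mc W(F)\overline{\mc W(F')}$. Restriction to $[\bG']$ is isometric, as in Section \ref{case}.
\end{proof}

\subsection{Matching at split primes}
We need a version for $\bR$ of a small part of the correspondence studied in \cite{BGS}.

\begin{lem}\label{match}
Let $\bH$ be split at $p$, and let $\rho_1,\rho_2,\rho_3$ be irreducible representations of $\GL_3(\Q_p)$. Suppose there is a non-zero $\bR(\Q_p)$-map $\Pi_p\to\rho_1\otimes\rho_2\otimes\rho_3$. If one $\rho_i$ is generic, then the other two have the same cuspidal support.
\end{lem}

\begin{proof}
An inner automorphism of $\bH$ permutes the factors cyclically, so assume that $\rho_1$ is generic. Let $\Omega^\circ\cong\GL_1\times\GL_3$ be the set of $\omega$ which are generic on $\bN'$. By \eqref{MSeq}, we obtain a non-zero map
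\[ C_c^\infty(\Omega^\circ)\to(\rho_1)_Z\otimes\rho_2\otimes\rho_3 . \]
Embed $\GL_3\times\GL_3$ in $\bR$ by taking $g_1=\mathrm{diag}(1,\det(g_2g_3)^{-1},1)$. This group lies in $\ker\nu$. Up to a simultaneous contragredient, it acts on $\Omega^\circ$ by $X\mapsto g_2X\,{}^tg_3$ on $\GL_3$, and through a power of $\det(g_2g_3)$ on $\GL_1$.

Hence, in every irreducible subquotient of the source, the two factors have equal cuspidal support. The irreducible subquotients of the target have the form $\rho_2\chi\otimes\rho_3\chi$ for a character $\chi$.
\end{proof}

\subsection{Key identity}

\begin{prop}\label{key}
Let $\Theta_i$ have profile $\phi_i$, and suppose that $f_i(g)=\phi_i(\omega_g)$ has compact support on $G$. Then
\[ I\big(\theta(\Theta_1,\Psi_1),\theta(\Theta_2,\Psi_2)\big)
=c\sum_{\pi\in\mc A}\iota_\pi\tr_\pi(f_1,\Psi_1)\overline{\tr_\pi(f_2,\Psi_2)} . \]
\end{prop}

\begin{proof}
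Drop the index $i$. By Lemma \ref{four} and the second description of $\Omega$, we have for $x,y\in G$
\begin{equation}\label{kernel}
\mc W\big((x,y)\Theta\big)=\sum_{\gamma\in\bG(\Q)}\Theta_{\omega_\gamma}((x,y))=\sum_{\gamma\in\Gamma}f(x^{-1}\gamma y).
\end{equation}
This is the kernel of $f$ on $L^2(\Gamma\bs G)$.

In the same way, the constant term of $\Theta$ along $\bN'$ is $\Theta_{\bN}$. Let $\Theta^\flat$ be $\Theta$ minus its average over $[\bG\times\bG]$. By Lemma \ref{four}(c), $\Theta^\flat$ is cuspidal on $\bR$. It gives the same lift on $[\bG']$, because $\Psi$ has mean zero.

Decompose $\Theta^\flat$ into restrictions of cuspidal representations $\tau\otimes\pi\otimes\pi'$ of $\U(V)\times\U(D)^2$ \cite[Chapter 4]{HS}. Consider a non-zero component with $\tau$ generic. The representations $\pi,\pi'$ are not both characters. By Lemma \ref{match}, neither is a character, so both are generic at almost all split primes.

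A second application of the lemma shows that $\tau$ and $\pi$ have the same Satake parameters at almost all split primes, up to a contragredient fixed by our identifications. Isobaric representations over $E$ are determined by their components at almost all primes of degree one \cite{Ra}. So the base changes agree, up to that contragredient.

The generic member of a packet is unique, so the twist classes of $\tau$ and $\pi$ determine each other. By \eqref{kernel}, the $\tau$-component of $\theta(\Theta,\Psi)|_{[\bG']}$ therefore has Whittaker coefficient $\tr_\pi(f,\Psi)$. Now sum Lemma \ref{LMlem} over the twist classes of $\tau$.
\end{proof}

\section{Inner product}

This section computes the limit of the left side of Proposition \ref{key}. For $T\ge1$, let $g_T\in G_2(\R)$ be the torus element with $\alpha(g_T)=T^{-1}$ and $\beta(g_T)=T^3$. Then $\nu(g_T)=T^3$. If $\Theta$ has profile $\phi$, then
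\begin{equation}\label{scale} g_T\Theta\ \text{ has profile }\ T^6\phi(a,TX). \end{equation}

\subsection{Uniform decay}
On $\g'=\operatorname{Lie}\bG'(\R)$, define $|X|_T=|\Ad(g_T^{-1})X|$, using a fixed norm on $\g_2$. The Lie bracket is bounded for these norms, uniformly in $T$. For a smooth vector $v$, let $S_T(v)$ be the supremum of $\|X_1\cdots X_rv\|$ over $0\le r\le m$ and $|X_i|_T\le1$. Put
\[ n_T(x)=\exp(x_1u_1+Tx_2u_2+T^3x_3z),\qquad x\in\R^3. \]

\begin{prop}\label{decay}
Uniformly in $T\geq 1$ and in the unitary representation of $\bG'(\R)$,
\[ |\langle n_T(x)v,u_1^mv'\rangle|\ll(1+|x|)^{-4}S_T(v)S_T(v'). \]
\end{prop}

\begin{proof}
Complete $z$ to an $\mf{sl}_2$-triple $(z,h,\bar z)$ for the root $3\alpha+2\beta$. Put $\bar u_i=[\bar z,u_i]$, and let $j$ span the compact part of the centraliser of $h$ in $\g'$. By \eqref{basis}, the norms of this basis are bounded as follows:
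\[ \begin{array}{c|cccccccc}
X&z&u_1&u_2&h&j&\bar u_1&\bar u_2&\bar z\\ \hline
|X|_T\ll&T^{-3}&1&T^{-1}&1&T&T^3&T^2&T^3
\end{array} \]

Put $n=n_T(x)$ and $L=1+|x|$. Suppose that $\xi\in\g'^*$ and $\xi\circ\Ad(n)$ both have dual norm at most $1$. We claim that
\begin{equation}\label{small} |\xi(u_1)|\ll L^{-1/4}. \end{equation}

View $\xi$ as a $3\times3$ matrix through the trace form, and set $P(X)=i\tr(\xi^2X)$. Then $P(X)$ is a quadratic form in the coordinates of $\xi$, of the same $h$-weight as $X$.

The monomial $\xi(u_1)\xi(j)$ does not occur in $P(u_2)$. Indeed, the anticommutator with $j=i\,\mathrm{diag}(1,-2,1)$ is a scalar on the space of weight $-1$. So the coefficient is a multiple of $\tr(u_1^*u_2)=0$, where $u_1^*$ is the dual basis vector.

The table now shows that both $\ell=P$ and $\ell=T\xi$ satisfy
\[ \ell(z),\ \ell(u_2)\ll1,\qquad \ell(u_1)\ll T,\qquad \ell(h)\ll T^3 . \]
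By equivariance, so does $\ell\circ\Ad(n)$. On the other hand,
\begin{gather*}
\Ad(n)u_2=u_2+x_1z,\qquad \Ad(n)u_1=u_1-Tx_2z,\\
\Ad(n)h=h-x_1u_1-Tx_2u_2-2T^3x_3z .
\end{gather*}
Hence $x_1\ell(z)$ and $x_2\ell(z)$ are bounded, and $x_3\ell(z)\ll1+|x_1|+|x_2|$. It follows that $\ell(z)^2\ll L^{-1}$.

Now $P(z)$ is a definite quadratic form in $\xi(u_1),\xi(u_2)$, plus multiples of $\xi(z)\xi(j)$ and $\xi(z)\xi(h)$. The last two are $O(|T\xi(z)|)$. This proves \eqref{small}.

By duality, \eqref{small} gives $u_1=X_1+\Ad(n)X_2$ with $|X_i|_T\ll L^{-1/4}$. Thus
\[ \langle nv,u_1^mv'\rangle=\langle nv,X_1u_1^{m-1}v'\rangle-\langle nX_2v,u_1^{m-1}v'\rangle . \]
Since $(\operatorname{ad}u_1)^5=0$, moving $X_1$ to the right leaves at least $u_1^{m-5}$ on the left. So we gain $L^{-1/4}$ at the cost of five powers of $u_1$. Repeat this sixteen times.
\end{proof}

\subsection{The limit}
Let $A\subset G_2(\R)$ be the abelian unipotent group with roots $3\alpha+\beta$, $2\alpha+\beta$ and $3\alpha+2\beta$. By \eqref{basis}, $g_T^{-1}n_T(x)g_T$ converges to a linear parametrisation of $A$. Also $\Ad(g_T^{-1})u_1$ converges to a non-zero multiple $u_\infty$ of $e_{3\alpha+\beta}$. For cusp forms on $G_2$, put
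\[ I_\infty(F,F')=\int_A\langle n\,u_\infty^mF,\,u_\infty^mF'\rangle_{[G_2]}\,\psi(n)^{-1}\,dn . \]
This is the density at $\psi$ of the spectral measure of $(F,F')$ under $A$.

The group $\bG'(\R)$ is generated by unipotents, is maximal among connected subgroups of $G_2(\R)$, and lies in no proper parabolic. It is the stabiliser of a vector in the $7$-dimensional representation. That vector is a definite binary quadratic form for $\bM\cap G_2=\GL_2$, so $g_T\to\infty$ modulo $\bG'(\R)$. By \cite{EMS} and strong approximation, the translates $[\bG']g_T$ equidistribute in $[G_2]$.

Suppose that cusp forms $F_T\to F$ and $F'_T\to F'$ converge uniformly with all derivatives, at a fixed level. Then $S_T(g_TF_T|_{[\bG']})$ is bounded, and likewise for derivatives and for $F'_T$. Substitute $n=n_T(x)$ in the definition of $I$, so that $dn=T^4dx$. Equidistribution gives convergence of the integrand, and Proposition \ref{decay} dominates it. Hence $I_\infty$ converges absolutely, and
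\begin{equation}\label{limit} T^{-4}I(g_TF_T,g_TF'_T)\longrightarrow I_\infty(F,F'). \end{equation}

Fix a small $\varepsilon>0$. Let $f_T\in C_c^\infty(G)$ be supported in $\exp\{|X|\le\varepsilon\}$. We call this family \emph{admissible with symbol} $\mf a\in C_c^\infty(\g)$ if
\[ T^{-5}f_T(\exp(X/T))\longrightarrow\hat{\mf a}(X)=\int_\g\mf a(\xi)e^{-i\langle\xi,X\rangle}d\xi \]
in the Schwartz space. The left side is taken to be zero for $|X|>\varepsilon T$.

\begin{thm}\label{general}
For admissible families $f_{i,T}$ with symbols $\mf a_i$, and $\Psi_i\in C_0^\infty(\Gamma\bs G)$, the limit
\[ B(\mf a_1,\Psi_1;\mf a_2,\Psi_2)=\lim_{T\to\infty}\frac1{T^2}\sum_{\pi\in\mc A}\iota_\pi\tr_\pi(f_{1,T},\Psi_1)\overline{\tr_\pi(f_{2,T},\Psi_2)} \]
exists and is continuous in the symbols. It equals $c\,I_\infty(\theta(\Theta_1,\Psi_1),\theta(\Theta_2,\Psi_2))$ for any $\Theta_i$ whose profile satisfies $\phi_i(1,X/2)=\hat{\mf a}_i(X)$ on $\g$.
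\end{thm}

\begin{proof}
Such $\Theta_i$ exist by Lemma \ref{profile}, and they can be chosen continuously in $\mf a_i$. Drop the index. By \eqref{cayley},
\[ \omega_{\exp(X/T)}\,g_T=[\det\cosh(X/2T),\ T\tanh(X/2T)]. \]
On $|X|\le2\varepsilon T$ these maps are embeddings, and they converge locally smoothly to $X\mapsto[1,X/2]$. Their derivatives of positive order are uniformly bounded. The same holds for the left inverse $[a,X']\mapsto2T\operatorname{artanh}(X'/T)$.

Cut off $\phi$ smoothly to $|X'|\le\varepsilon T/2$. The difference between $T^{-5}f_T(\exp(X/T))$ and the pullback of this function tends to $0$ in the Schwartz space. Extend the difference by the left inverse, with fixed cutoffs in $a$ and in the trace, and add it. We obtain Schwartz functions $\phi_T\to\phi$ with
\[ \phi_T(\omega_g\,g_T)=T^{-5}f_T(g)\qquad\text{for all }g\in G. \]

Applying Lemma \ref{profile} to $\phi_T-\phi$ gives $\Theta_T\to\Theta$ with profile $\phi_T$. By \eqref{scale}, the function attached to $g_T\Theta_T$ in Proposition \ref{key} is $Tf_T$. That proposition and \eqref{limit} give the result.
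\end{proof}

\subsection{Two symmetries}
Let $\Box$ be the Laplacian of the trace form on $\g$. Let $p_2,p_3$ be real homogeneous generators of the invariant polynomials on $\g$.

\begin{prop}\label{sym}
The operators $\mf a\mapsto p_d\mf a$ and $\mf a\mapsto\Box\mf a$ are symmetric for $B$.
\end{prop}

\begin{proof}
Let $z_d$ be the central element of $U(\g)$ which corresponds to $p_d$ under the Harish-Chandra isomorphism. It acts on each unitary $\pi$ by the real number $p_d(\lambda_\pi)$, where $i\lambda_\pi$ is the infinitesimal character. In the coordinate $\exp(X/T)$, an invariant vector field divided by $T$ tends to a constant vector field. So $T^{-d}z_d*f_T$ is admissible with symbol $p_d\mf a$. This gives the first claim.

The group $\exp(\R e_{\alpha+\beta})$ commutes with $u_\infty$ and normalises $A$, preserving $\psi$ and $dn$. So $e_{\alpha+\beta}$ is skew for $I_\infty$. By \eqref{chart}, it multiplies a profile by $ic\,a\tr(X^\sharp)$, with $c$ real. For $a=1$ and $X$ traceless, this is $-\frac12ic\tr(X^2)$. Multiplication of $\hat{\mf a}$ by $-\tr(X^2)$ corresponds to $\Box$.
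\end{proof}

\section{Variance of holomorphic forms}

We now prove Theorem \ref{main}.

\subsection{Test functions}
Use the Hermitian form $\mathrm{diag}(1,1,-1)$. The conjugate of the matrix coefficient of the extreme vector of weight $(k,l)$ is $\delta_1^k\delta_2^l$, where
\[ \delta_1(g)=1/\bar g_{33},\qquad \delta_2(g)=g_{22}/\bar g_{33}. \]
One has $|\delta_i|\le1$, and $\delta_1=\delta_2=1$ only at $g=1$. The formal degree is $d_{k,l}=c(l+1)(k-2)(k+l-1)$. For $\eta\in C_c^\infty((0,\infty)^2)$, put
\[ f_T=\sum_{k,l}\eta(k/T,l/T)\,d_{k,l}\,\delta_1^k\delta_2^l . \]
For large $T$ these discrete series are integrable. By Schur orthogonality,
\begin{equation}\label{exact} \tr_\pi(f_T,\Psi)=\eta(k/T,l/T)\,\mu_\pi(\Psi)\qquad(\pi\in\mc A_{k,l}), \end{equation}
and the trace vanishes for all other $\pi$.

Identify $(0,\infty)^2$ with a Weyl chamber in $\mf t=\operatorname{Lie}\T$, by requiring
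\[ \textstyle\sum_i\lambda_i\log\delta_i(\exp X)=-i\langle\lambda,X\rangle+O(|X|^2). \]
Let $\mc U\subset\g$ be the open set of conjugates of this chamber. Put $\Delta(\lambda)=\lambda_1\lambda_2(\lambda_1+\lambda_2)$.

\begin{lem}\label{adm}
Let $b\in C_c^\infty(\T\bs G)$. Up to an error whose derivatives all have $L^1$-norm $O(T^{-\infty})$, the family $f_T^b$ is admissible. Its symbol is supported in $\mc U$ and is given by
\[ \mf a_{\eta,b}(\Ad(g^{-1})\lambda)=c\,\eta(\lambda)\Delta(\lambda)^{-1}b(g). \]
\end{lem}

\begin{proof}
Outside any neighbourhood of $1$, one of the $\delta_i$ stays away from $1$. Summation by parts then gives $O(T^{-\infty})$, and the factor $|g_{33}|^{-k}$ controls infinity. Near $1$, Poisson summation replaces the sum by an integral, with the same error.

So, for a cutoff $\chi$ of small support, we may replace $T^{-5}f^b_T(\exp(X/T))$ by
\[ \iint b(g)\,\chi(\Ad(g)X/T)\,\eta(\lambda)\,T^{-3}d_{T\lambda}\;e^{\Phi}\,dg\,d\lambda, \]
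where
\[ \Phi=T\sum_i\lambda_i\log\delta_i\big(\exp(\Ad(g)X/T)\big)=-i\langle\Ad(g^{-1})\lambda,X\rangle+O(|X|^2/T). \]
We have $\operatorname{Re}\Phi\le0$. The derivatives of $\Phi$ in $(g,\lambda)$ are $O(|X|)$, and those involving $X$ are $O(1)$.

The map $(g,\lambda)\mapsto\Ad(g^{-1})\lambda$ is a submersion. Hence the $(g,\lambda)$-gradient of $\Phi$ is $\gg|X|$ on the support. Integration by parts bounds the integral in the Schwartz space, uniformly in $T$. It converges pointwise, and therefore in that space. Weyl's formula $d\xi=c\Delta^2\,d\lambda\,dg$ identifies the symbol.
\end{proof}

The error in Lemma \ref{adm} is negligible in Theorem \ref{general}, since $\iota_\pi$ and the number of $\pi$ grow polynomially.

By \cite{DM}, each $\Psi\in C_0^\infty(\mc P)$ is a finite sum of terms $b*\Psi'$, with $b$ as above and $\Psi'\in C_0^\infty(\Gamma\bs G)$. So \eqref{conj}, \eqref{exact} and Theorem \ref{general} show that the measures
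\[ T^{-2}\sum_{k,l}\sum_{\pi\in\mc A_{k,l}}\iota_\pi\,\mu_\pi(\Psi_1)\overline{\mu_\pi(\Psi_2)}\ \delta_{(k/T,\,l/T)} \]
are locally bounded, and converge vaguely to a measure $\mc V(\Psi_1,\Psi_2)$. Moreover,
\begin{equation}\label{BV} B(\mf a_{\eta_1,b_1},\Psi'_1;\mf a_{\eta_2,b_2},\Psi'_2)=\int\eta_1\bar\eta_2\,d\mc V(b_1*\Psi'_1,b_2*\Psi'_2). \end{equation}

\subsection{The shape of the limit}
For each of the three positive roots $r$ of $\T$, let $C_r\in U(\g)$ be the part of the Casimir element in the root plane of $r$. With suitable real scalings of the $C_r$, the Laplacian in polar coordinates is
\begin{equation}\label{polar} \Box\,\mf a_{\eta,b}=\mf a_{\Box_{\mf t}\eta,\,b}+\sum_r\mf a_{r^{-2}\eta,\,C_rb}. \end{equation}
Here $C_r$ differentiates $b$ on the left, so that $(C_rb)*\Psi=C_r(b*\Psi)$.

By Proposition \ref{sym}, the commutator $[\Box,p_d]$ is skew for $B$. By \eqref{polar}, it acts only on $\eta$, as $2v_d+\operatorname{div}v_d$, where $v_d$ is the gradient of $p_d|_{\mf t}$. Hence \eqref{BV} gives
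\[ \int\operatorname{div}(\eta_1\bar\eta_2\,v_d)\,d\mc V=0\qquad(d=2,3). \]
The fields $v_2,v_3$ are independent at every point of the chamber. So $\mc V(\Psi_1,\Psi_2)$ is a constant $Q(\Psi_1,\Psi_2)$ times Lebesgue measure. This proves the asymptotic formula. The form $Q$ is continuous by the Banach--Steinhaus theorem.

\begin{proof}[Proof of (i)]
Apply the symmetry of $\Box$ itself. The terms with $\Box_{\mf t}$ cancel, since $\mc V$ is a multiple of Lebesgue measure. The three functions $r^{-2}$ are linearly independent. So each $C_r$ is symmetric for $Q$, as it is for $\langle\,,\rangle$.

The $K$-types of $\sigma$ have multiplicity one. Those with a $\T$-fixed vector have a single fixed line, and are distinguished by the $C_r$ of the compact root. So $Q=\langle\mc D\,\cdot,\cdot\rangle$ on the $K$-finite part of $\sigma^{\T}$, for an operator $\mc D$ which is diagonal in the $K$-types. This operator commutes with every $C_r$.

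The algebra $U(\g)^{\T}$ is generated by $\mf t$, the centre and the $C_r$. Indeed, its associated graded algebra is generated by $\mf t$, the products $\xi_{ij}\xi_{ji}$, and the two products $\xi_{12}\xi_{23}\xi_{31}$ and $\xi_{13}\xi_{32}\xi_{21}$. A commutator of two $C_r$ gives the difference of the last two, and the cubic Casimir gives their sum.

This algebra acts irreducibly on the $K$-finite part of $\sigma^{\T}$. Hence $\mc D$ is a scalar, and (i) follows by continuity.
\end{proof}

\begin{proof}[Proof of (ii)]
Apply \cite{DM} inside $\sigma_i$. For $\Psi'\in\sigma_i$, Fourier expansion along $[\U(1)]$ writes $\theta(\Theta,\Psi')$ as a finite sum of lifts from twists $\sigma_i\chi$ on $\mathrm{PU}(D)$.

By \cite{SW}, at almost all split primes the spherical Hecke algebras of $G_2$ and $\mathrm{PGL}_3$ match on $\Pi_p$, through the inclusion $\mathrm{SL}_3(\C)\subset G_2(\C)$. So each summand is a Hecke eigenform there, with standard parameter $1\oplus\sigma_i\chi\oplus(\sigma_i\chi)^\vee$.

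Distinct eigenspaces are orthogonal for $I_\infty$. By \cite{Ra}, the eigenvalues can agree only if $\sigma_2$ is a twist of $\sigma_1$ or of $\sigma_1^\vee$.
\end{proof}

\subsection{Non-vanishing}
Choose a non-zero traceless $X_0\in J$ which is integral outside $S$ and satisfies $\phi_f([1,X_0])\ne0$. Any sufficiently divisible element will do. Let $\mc X$ be the set of $X\in J$ which are integral outside $S$ and have the same characteristic polynomial as $X_0$. Define a function on $\Gamma\bs G$ by
\[ \vartheta_{\mf a}(x)=\sum_{X\in\mc X}\phi_f([1,X])\,\hat{\mf a}(2x^{-1}Xx). \]

\begin{lem}\label{van}
If $\Psi\in\sigma$ is $K$-fixed and $c(\sigma)=0$, then $\int\Psi\vartheta_{\mf a}=0$ for all $\mf a\in C_c^\infty(\mc U)$.
\end{lem}

\begin{proof}
By linearity and density, we may take $\mf a=\mf a_{\eta,b}$. Then $B(\mf a,\Psi;\mf a,\Psi)=0$ by \eqref{BV} and (i).

Take $\Theta=\Theta^\kappa$ with $\kappa=w(a,s,\tr X)\,\hat{\mf a}(2X^0)$. Here $X^0$ is the traceless part of $X$, and $w$ has compact support with $w(1,0,0)=1$.

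Consider the elements $q=t\,x_\alpha(y)\,x_{-\beta}(s)$ of $G_2(\R)$, where $t$ is in the connected centre of $\bM(\R)$ and $y$ is a scalar. They normalise $A$, and they move $\psi$ over an open set $O\subset\hat A$ with coordinates $(a,s,\tr X)$. Convolve $\Theta$ with a Schwartz function on $A$ whose Fourier transform has compact support in $O$ and equals $1$ on the support of $w$. This does not change $\kappa$. The spectral measure of $F=\theta(\Theta,\Psi)$ under $A$ is now supported in $O$.

The profile of each $q\Theta$, restricted as in Theorem \ref{general}, is a multiple of $\hat{\mf a}$. Hence $I_\infty(qF,qF)=0$. So the spectral measure of $F$ has a continuous density on $O$ which vanishes everywhere, and $F=0$.

By \eqref{chart}, $\int\Psi\vartheta_{\mf a}$ is a Fourier coefficient of $F$ along $\bN\cap G_2$. So it vanishes.
\end{proof}

\begin{proof}[Proof of (iii)]
Suppose that (iii) fails. By Lemma \ref{van}, the functions $\vartheta_{\mf a}$ with $K$-invariant $\mf a\in C_c^\infty(\mc U)$ lie in one finite-dimensional subspace of $C^\infty(Y)$.

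Let $\xi_0\ne0$ be central in $\mf k$ and in the closure of the chamber. Choose a $K$-invariant $\mf a_0\in C_c^\infty(\g)$, supported where the $\mf{su}(2)$-component is non-zero, with $\hat{\mf a}_0(2X_0)\ne0$. A non-negative function supported close to $0$ will do. For large $R$, the function $\mf a_0(\cdot-R\xi_0)$ is supported in $\mc U$. Its theta series is
\[ \sum_{X\in\mc X}\phi_f([1,X])\,\hat{\mf a}_0(2x^{-1}Xx)\,e^{-2iR\langle\xi_0,x^{-1}Xx\rangle}. \]
This is bounded uniformly in $R$. By finite-dimensionality, so are its derivatives in $x$.

But a first derivative equals $R$ times an absolutely convergent exponential series in $R$, plus $O(1)$. The real analytic functions $x\mapsto\langle\xi_0,x^{-1}Xx\rangle$ are distinct and non-constant. So, at a generic point and in a generic direction, that series has distinct frequencies and a non-zero coefficient at $X_0$. It therefore does not tend to $0$, a contradiction.
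\end{proof}

\section{Variance of Maass forms}

We finally deduce Theorem \ref{maass} from Theorem \ref{general}.

\subsection{Preliminaries and set-up}
Let $K_0=\SU(2)$, and let $P_0=M_0A_0N_0$ be a minimal parabolic of $G$. Then $G=P_0K_0$ with unique factorisation. Identify $\R\times(0,\infty)$ with a half-plane $\mf c^+\subset\mf m_0\oplus\operatorname{Lie}A_0$. The principal series with parameter in $\mf c^+$ are irreducible, and we realise them on $L^2(K_0)$.

The space $\mf q=\mf k_0^\perp$ is dual to $\operatorname{Lie}P_0$. For $\lambda\in\mf c^+$, let $\xi_\lambda\in\mf q$ be the element which restricts to $\lambda$. It is conjugate to $\lambda$ under $N_0$. The map
\[ \xi(k,\lambda)=\Ad(k^{-1})\xi_\lambda \]
is an open embedding of $K_0\times\mf c^+$ in $\mf q$, since the eigenvalues and the attracting fixed point of $\xi$ recover $\lambda$ and $k$.

Let $\Psi\in C_0^\infty(\Gamma\bs G)$ be $K$-finite. Put
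\[ \ell_\pi(\Psi,v)=([\Psi]v)(1),\qquad \mu_\pi(\Psi)=\ell_\pi(\Psi,1). \]
This is the microlocal lift of \cite{SV}, with the weight allowed to vary. For $\Psi$ on $Y$ it is the earlier $\mu_\pi(\Psi)$, because $[\Psi]$ then preserves the line of constants. Sobolev's inequality on $K_0$ gives $\ell_\pi(\Psi,v)\ll_\Psi\|v\|_{C^2}$, uniformly in $\pi$.

Below, $\lambda=\lambda_\pi/T$ lies in a fixed compact set $\mc C\subset\mf c^+$. We write $\mc E$ for any quantity which, for every $N$, is
\[ O\Big(T^{-1}\sum\nolimits_{\Psi'}|\mu_\pi(\Psi')|+T^{-N}\Big). \]
Here $\Psi'$ runs over a finite set of $K$-finite functions of mean zero, which depends only on $\Psi$ and $N$.

\begin{lem}\label{local}
For $v$ in a bounded subset of $C^\infty(K_0)$, one has $\ell_\pi(\Psi,v)=v(1)\mu_\pi(\Psi)+\mc E$.
\end{lem}

\begin{proof}
We integrate by parts as in \cite{SV}. An element $X\in\operatorname{Lie}P_0$ acts by $iTm_X+D_X$, where $m_X(k)=\langle\xi(k,\lambda),X\rangle$ and $D_X$ is a fixed operator of first order. Evaluation at $1$ is an eigenfunctional for $X$, with eigenvalue $iTm_X(1)+\rho(X)$. The commutator of $\pi(X)$ and $[\Psi]$ is $[X\Psi]$. Hence
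\[ iT\,\ell_\pi\big(\Psi,(m_X-m_X(1))v\big)=\ell_\pi\big(\Psi,(\rho(X)-D_X)v\big)-\ell_\pi(X\Psi,v). \]
Since $k\mapsto\xi(k,\lambda)$ is an embedding, the functions $m_X-m_X(1)$ generate the ideal of functions vanishing at $1$, uniformly in $\lambda$. Apply the identity to $v-v(1)$, and iterate $N$ times.
\end{proof}

\subsection{Test functions}
Let $\eta\in C_c^\infty(\mf c^+)$. Choose $e_0\in C^\infty(K_0)$ with $\int e_0(k)\,k\Psi\,dk=\Psi$. Define $H\in C_c^\infty(\mf q)$ by $H(\xi(k,\lambda))=\eta(\lambda)e_0(k)$. For a cutoff $\chi$ of small support with $\chi(0)=1$, put
\[ f_T(\exp X)=T^5\chi(X)\int_{\mf q}H(\xi)e^{-iT\langle\xi,X\rangle}d\xi . \]

Write $\Psi=\sum b_j*\Psi_j$ by \cite{DM}. The map $(g,\xi)\mapsto\Ad(g^{-1})\xi$ is a submersion over the support of $H$. Pushing forward along it gives
\[ T^{-5}f_T^{b_j}(\exp(X/T))=\int_\g\mf a_j(\xi,X/T)e^{-i\langle\xi,X\rangle}d\xi,\qquad \mf a_j\in C_c^\infty(\g\times\g). \]
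So each $f_T^{b_j}$ is admissible. Its symbol is supported on conjugates of $\operatorname{supp}\eta$.

\begin{lem}\label{trace}
One has $\tr_\pi(f_T,\Psi)=c\,\eta(\lambda)\mu_\pi(\Psi)+\mc E$.
\end{lem}

\begin{proof}
Computing the trace from the kernel of $\pi(f_T)$ on $K_0$ gives
\[ \tr_\pi(f_T,\Psi)=\int_{K_0}\ell_\pi(k\Psi,v_k)\,dk,\qquad
v_k(r)=\int_{P_0}f_T(k^{-1}r^{-1}pk)\,\chi_\pi(p)\,dp . \]
Here $\chi_\pi$ is the inducing character, including the modulus factor, and $dp$ is left Haar measure.

Replace $p$ by the variable $X=T\log(r^{-1}p)\bmod\mf k_0$, which ranges over a space of dimension $5$. The integrand becomes the Schwartz function $\hat H(\Ad(k^{-1})X)$, times a factor whose $r$-derivatives are bounded by polynomials in $X$, uniformly in $T$. So $v_k$ is bounded in $C^\infty(K_0)$.

At $r=1$, that factor is $c\,e^{i\langle\xi_\lambda,X\rangle}+O((1+|X|)^2/T)$. Fourier inversion gives $v_k(1)=c\,\eta(\lambda)e_0(k)+O(1/T)$. The functions $k\Psi$ span a finite-dimensional space, so Lemma \ref{local} finishes the proof.
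\end{proof}

\subsection{Proof of Theorem \ref{maass}}
Put
\[ \|\Psi\|_T^2=T^{-2}\sum_{\lambda_\pi\in T\mc C}\iota_\pi|\mu_\pi(\Psi)|^2 . \]
This is $O_\Psi(T^{N_0})$ for a fixed $N_0$. Take $\eta=1$ on $\mc C$. Lemma \ref{trace}, \eqref{conj} and Theorem \ref{general} give
\[ \|\Psi\|_T\ll1+T^{-1}\sum\nolimits_{\Psi'}\|\Psi'\|_T . \]
Finitely many iterations give $\|\Psi\|_T\ll1$ for every $\Psi$. So the errors $\mc E$ contribute $O(1/T)$ to the normalised variance sums over $T\mc C$.

Now let $\eta$ be arbitrary, and let $\mc C$ be a neighbourhood of its support. It remains to discard from Theorem \ref{general} the $\pi$ which are not principal series with parameter in $T\mc C$.

The map $p=(p_2,p_3)$ embeds $\mf c^+$ as an open subset of $\R^2$. By the subrepresentation theorem, any $\pi$ with $p(\lambda_\pi/T)\in p(\mc C)$ is a principal series with parameter in $T\mc C$. Choose a real polynomial $R$ with $|R|\le\frac12$ near $p(\operatorname{supp}\eta)$ and $|R|\ge1$ outside $p(\mc C)$.

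Insert $R(p(\lambda_\pi/T))^N$ in the sum for the family $f_T^{b_j}$, as in Proposition \ref{sym}. If $\mf a$ is its symbol, the upper limit of the contribution of the unwanted $\pi$ is at most
\[ B\big((R\circ p)^N\mf a,\Psi_j;\,(R\circ p)^N\mf a,\Psi_j\big). \]
This tends to $0$ as $N\to\infty$, by continuity of $B$.

So the limit in Theorem \ref{maass} exists for $h=\eta_1\bar\eta_2$. The bound on $\|\Psi\|_T$ extends it to all continuous $h$ of compact support. The last assertion of the theorem follows by positivity and dyadic summation. \qed

\end{document}
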